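\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tom}{\tilde\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}

\title{\textbf{Light Cone Bounds at All Energies\\ in Non-relativistic QED}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
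The electrons of non-relativistic quantum electrodynamics (QED) have a Galilean kinetic energy, which puts no limit on their speed. We prove that the quantized radiation field imposes one. For any number of electrons, any non-zero coupling constant, any ultraviolet cutoff and any energy, the mean velocity of an electron over long times does not exceed the speed of light. Consequently, an initially localized state of bounded energy decays pointwise, faster than every power, outside each cone wider than the light cone. The mechanism is Cherenkov radiation, and the proof is non-perturbative.
\end{abstract}

\section{Introduction}

Below the ionization threshold, the electrons in the Pauli-Fierz model of non-relativistic QED stay close to the nuclei. Their wave function decays exponentially, in the $L^2$-sense \cite{BFS,G} and, as shown by Matte \cite{M} and by Griesemer and Ku{\ss}maul \cite{GK}, also pointwise. Above the threshold electrons escape, and their non-relativistic kinetic energy allows them to start out faster than light. Physically one expects such an electron to emit Cherenkov radiation until it is no longer superluminal \cite{Sp,DFP}. In this paper we prove that electrons cannot outrun light over long times, and we derive pointwise bounds that hold at all energies.

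Let $H$ be the Pauli-Fierz Hamiltonian of $N$ electrons with spin, in the potential of static nuclei and in units where the speed of light is $1$. For a configuration $x=(x_1,\dots,x_N)\in\R^{3N}$ put $|x|_\infty=\max_j|x_j|$. We show that, for every coupling constant $\alpha>0$, \emph{every} state $\psi$ and every $c>1$,
\begin{equation}\label{intro1}
 \lim_{|t|\to\infty}\big\|\one(|x|_\infty\ge c|t|)\,e^{-itH}\psi\big\|=0 .
\end{equation}
Moreover, for $f\in C_0^\infty(\R)$ and all $m\in\mathbb N$,
\begin{equation}\label{intro2}
 \big|\big(e^{-itH}f(H)\varphi\big)(x)\big|\le C\,\la x\ra^{-m}\,\|\la x\ra^m\varphi\|
 \qquad\text{if } |x|_\infty\ge c|t| ,
\end{equation}
where the left side is the norm in spin and Fock space. There is no condition on the location of $\supp f$. Both statements are false for $\alpha=0$.

These bounds are consequences of a stationary estimate on the velocity operators $v_j=i[H,x_j]$. For every energy $\lambda$ and every unit vector $e$,
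\begin{equation}\label{intro3}
 \lim_{\delta\to0}\big\|\one(|H-\lambda|\le\delta)\;e\cdot v_j\;\one(|H-\lambda|\le\delta)\big\|\le 1 .
\end{equation}
The constant $1$ cannot be improved. The difficulty in proving \eqref{intro3} is that there is no small parameter. An electron recoils when it emits a photon, it may reabsorb the photon later, and it may be bound to other electrons. Our argument has three steps.

Suppose that the largest velocity $c$ in \eqref{intro3} exceeds $1$, and take approximate eigenvectors in which it is attained. By maximality, the velocity \emph{operator} may be replaced by the \emph{vector} $ce$ whenever it multiplies a slowly varying observable. Photons of very long wavelength therefore see a cluster of electrons in uniform motion. In the second step we consider the distance from the cluster to the foremost of these photons. It decreases at a rate of at least $c-1$ as long as that photon is well ahead of the cluster. In a stationary state this event must therefore be unlikely. The same applies to the hindmost photon, and it follows that the number of soft photons around the cluster is bounded in probability. Finally, a uniformly moving charge with $c>1$ is in resonance with the photon modes on the Cherenkov cone $|k|=c\,e\cdot k$, and this is incompatible with a stationary cloud of finitely many photons.

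The closest earlier result is due to Fr\"ohlich, Griesemer and Schlein \cite{FGS1}. They proved that electrons of mass $m_{\rm el}$ propagate more slowly than light if the energy exceeds the ionization threshold by less than $m_{\rm el}/2$, and they point out how stringent the requirement of subluminal motion is for non-relativistic kinematics. Their estimate, like the maximal velocity bounds for Schr\"odinger operators \cite{APSS}, comes from energy conservation, so the speed it provides grows with the energy. Restrictions of this type also appear in the theory of Compton scattering \cite{FGS2}, and the maximal velocity bound for photons in \cite{BoFaSi} is proved below the ionization threshold. Concerning Cherenkov radiation, De Roeck, Fr\"ohlich and Pizzo \cite{DFP} showed that the weakly coupled massless Nelson model has no regular mass shell close to the superluminal part of the unperturbed one. Duerinckx and Shirley \cite{DS} studied this instability for massive bosons at weak coupling. Fr\"ohlich and Gang \cite{FG} proved deceleration to the speed of sound for a classical particle weakly coupled to a classical field. As far as we know, \eqref{intro1} was not known for any $\alpha>0$, even for a single electron without external potential.

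Several of our tools are borrowed. That very soft photons register the asymptotic velocity of a charge is a basic idea in the theory of infraparticles \cite{FMS,Bu}. The splitting of Fock space is taken from Derezi\'nski and G\'erard \cite{DG}, and Lemma \ref{lem:comm} is an instance of the positive commutators of Howland and Kato \cite{Ka}. The passage from \eqref{intro3} to $L^2$-bounds uses a variant of the Combes-Thomas argument \cite{CT}; see \cite{HSS,APSS} for related propagation estimates. The passage to pointwise bounds uses the semigroup inequality of \cite{GK}.

Since \eqref{intro3} is proved by contradiction, we obtain no estimate of the time an electron needs to slow down. Nor do we exclude that its limiting speed equals $1$. For this reason our results do not yet settle the existence of asymptotic electromagnetic fields at all energies.

Section \ref{sec:abstract} contains two abstract lemmas, and Section \ref{sec:model} introduces the model. The bound \eqref{intro3} is Theorem \ref{thm:main} in Section \ref{sec:velocity}. The propagation estimates are derived in Section \ref{sec:cone}, where \eqref{intro1} and \eqref{intro2} appear as Theorem \ref{thm:pointwise}.

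\section{Extremal sequences and a commutator inequality}
\label{sec:abstract}

Let $H$ be a self-adjoint operator, $\lambda\in\R$ and $P_\delta=\one(|H-\lambda|\le\delta)$. We call a bounded sequence of vectors $(\varphi_n)$ a \emph{Weyl sequence} if $(1-P_\delta)\varphi_n\to0$ for every $\delta>0$ or, equivalently, if $(H-\lambda)(H\pm i)^{-1}\varphi_n\to0$. We require neither normalization nor weak convergence, so the Weyl sequences form a vector space.

Let $Y=(Y_1,Y_2,Y_3)$ be a triple of bounded self-adjoint operators, and suppose that
$c\ge\lim_{\delta\to0}\sup_{|e|=1}\|P_\delta\, e\cdot Y P_\delta\|$. Then
\begin{equation}\label{weylpos}
 \liminf_{n\to\infty}\la\varphi_n,(c-e\cdot Y)\varphi_n\ra\ge0
\end{equation}
for all Weyl sequences and all unit vectors $e\in\R^3$. A Weyl sequence is called \emph{extremal} if $\la\varphi_n,(c-Y_3)\varphi_n\ra\to0$.

\begin{Lemma}\label{lem:extremal}
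Let $(\psi_n)$ be extremal and let $(\varphi_n)$ be a Weyl sequence.
\begin{enumerate}
\item[(i)] $\la\varphi_n,(Y_3-c)\psi_n\ra\to0$.
\item[(ii)] If $(\varphi_n)$ is extremal as well, then $\la\varphi_n,Y_\ell\psi_n\ra\to0$ for $\ell=1,2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Apply \eqref{weylpos} with $e=e_3$ to $\psi_n+tz_n\varphi_n$, where $t>0$ and the $z_n$ are suitable phases. This gives $2t\limsup|\la\varphi_n,(c-Y_3)\psi_n\ra|\le Ct^2$. Now let $t\to0$.

(ii) By (i) the extremal sequences form a vector space. By polarization we may therefore assume $\varphi_n=\psi_n$. Inequality \eqref{weylpos} with $e=e_3\cos t\pm e_\ell\sin t$ and small $t>0$ yields
$\sin t\,\limsup|\la\psi_n,Y_\ell\psi_n\ra|\le C(1-\cos t)$. Again let $t\to0$.
\end{proof}

The second lemma says, without any error term, that photons move with speed at most $1$. Write $k=(k_\perp,k_3)\in\R^3$ and let $y=i\nabla_k$ in $L^2(\R^3)$. Fix a smooth function $\mu:\R^2\to[2,\infty)$ with $\mu(k_\perp)=|k_\perp|^2$ for $|k_\perp|\ge2$, and set
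\begin{equation}\label{deftheta}
 \tom(k)=\sqrt{k_3^2+\mu(k_\perp)},\qquad \theta(t)=\frac{e^{2t}}{1+e^{2t}} .
\end{equation}
Then $\tom\ge1$, $\tom(k)=|k|$ for $|k_\perp|\ge2$, and $\tom$ has bounded first and second derivatives. Also $0<\theta'\le2\theta$.

\begin{Lemma}\label{lem:comm}
For all $a\in\R$ and either choice of sign,
\[
 -\theta'(\pm y_3-a)\le i[\tom,\theta(\pm y_3-a)]\le\theta'(\pm y_3-a).
\]
\end{Lemma}

\begin{proof}
By translation and reflection in $y_3$ it suffices to treat $\theta(y_3)$. The function $\tom$ is analytic in $k_3$ in a neighborhood of the strip $|\Im k_3|\le1$. For real $k_3$ and $|s|\le1$ write $\tom(k_\perp,k_3+is)=p+iq$. Then $pq=k_3s$ and $p^2-q^2=k_3^2-s^2+\mu$. If $|q|>|s|$, the first equation gives $|p|\le|k_3|$, which contradicts the second. Hence $|q|\le|s|$.

By the Paley-Wiener theorem it follows that $\|e^{y_3}e^{-it\tom}h\|\le e^{|t|}\|e^{y_3}h\|$. In other words, $e^{it\tom}e^{2y_3}e^{-it\tom}\le e^{2(y_3+|t|)}$ as quadratic forms. Since $r\mapsto r/(1+r)$ is operator monotone,
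\[
 e^{it\tom}\,\theta(y_3)\,e^{-it\tom}\le\theta(y_3+|t|).
\]
Subtract $\theta(y_3)$, divide by $|t|$, and let $t\to0$ from either side.
\end{proof}

\section{The Pauli-Fierz model}
\label{sec:model}

We use the model and the units of \cite{GK}. Let $\FF$ be the symmetric Fock space over $\hh=L^2(\R^3\times\{1,2\})$, let $\phi(h)=a(h)+a^*(h)$, and let $H_f=d\Gamma(|k|)$. The Hilbert space is
\[
 \HH=L^2(\R^{3N};\HH'),\qquad \HH'=(\C^2)^{\otimes N}\otimes\FF ,
\]
and $|\psi(x)|$ denotes the norm in $\HH'$. Inner products are linear in the second argument. For $z\in\R^3$ and $\ell=1,2,3$ define $G_\ell(z),F_\ell(z)\in\hh$ by
\begin{align*}
 [G_\ell(z)](k,\nu)&=\sqrt\alpha\,\one(|k|\le\Lambda)\,|k|^{-1/2}e^{-ik\cdot z}\,\varepsilon_\ell(k,\nu),\\
 [F_\ell(z)](k,\nu)&=-i\sqrt\alpha\,\one(|k|\le\Lambda)\,|k|^{-1/2}e^{-ik\cdot z}\,(k\wedge\varepsilon(k,\nu))_\ell .
\end{align*}
Here $\alpha,\Lambda\in(0,\infty)$ are arbitrary, and $\varepsilon(k,1),\varepsilon(k,2),k/|k|$ is an orthonormal basis of $\R^3$. Different choices of the polarization vectors are related by a unitary operator on $\FF$. We put
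\[
 A_{j\ell}=\phi(G_\ell(x_j)),\qquad B_{j\ell}=\phi(F_\ell(x_j)),\qquad \pi_j=-i\nabla_j+A_j .
\]
The Hamiltonian is
\begin{equation}\label{H}
 H=\sum_{j=1}^N\big(\pi_j^2+\sigma_j\cdot B_j\big)+V+H_f,\qquad
 V(x)=\sum_jV_1(x_j)+\sum_{i<j}V_2(x_i-x_j),
\end{equation}
where $\sigma_j$ are the Pauli matrices of the $j$th electron, $V_1,V_2\in L^2(\R^3)+L^\infty(\R^3)$ are real, and $V_2$ is even. This includes Coulomb potentials. The operator $H$ is self-adjoint on $D(-\Delta)\cap D(H_f)$ and bounded from below \cite{Hi,HH}. In particular $H_f$ and $\pi_{j\ell}$ are $H$-bounded. We prove everything on the full space $\HH$, so the results hold in particular for antisymmetric states.

The velocity of the $j$th electron is $v_j=i[H,x_j]=2\pi_j$. For a unit vector $e$ and $q\in\R$,
\begin{equation}\label{boost}
 e^{-iq\,e\cdot x_j}He^{iq\,e\cdot x_j}=H+q\,e\cdot v_j+q^2 .
\end{equation}
With $P_\delta=\one(|H-\lambda|\le\delta)$ as before, the \emph{maximal velocity at energy} $\lambda$ is
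\begin{equation}\label{defc}
 c(\lambda)=\lim_{\delta\to0}\ \max_j\ \sup_{|e|=1}\|P_\delta\,e\cdot v_j\,P_\delta\| .
\end{equation}
Let $P=\one(H\le\lambda+1)$. Section \ref{sec:abstract} applies to $Y=Pv_jP$ and $c=c(\lambda)$, and we call the corresponding extremal sequences \emph{$j$-extremal}. If a Weyl sequence lies in $\Ran P$, then $(H-\lambda)\psi_n\to0$, and $H_f\psi_n$ and $v_{j\ell}\psi_n$ are bounded.

\medskip
We next describe the operators whose commutators with $H$ will be used. Let $\mathcal D=H^1(\R^{3N};\HH')\cap D(H_f)$. By an \emph{observable} we mean a bounded operator $(\Phi\psi)(x)=\Phi(x)\psi(x)$, with $\Phi(x)$ acting on $\FF$ only, that has the following two properties. First, $\Phi$ and $\Phi^*$ map $\mathcal D$ into itself. Second, the commutators
\[
 \delta_0\Phi=i[H_f,\Phi],\qquad \delta_{j\ell}\Phi=i[\pi_{j\ell},\Phi],\qquad \delta'_{j\ell}\Phi=i[B_{j\ell},\Phi],
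\]
and those of $\Phi^*$, are $H_f$-bounded. An observable commutes with $V$ and with the spin matrices. Hence, for $\chi,\psi\in D(H)$,
\begin{multline}\label{commutator}
 i\la(H-\lambda)\chi,\Phi\psi\ra-i\la\Phi^*\chi,(H-\lambda)\psi\ra\\
 =\la\chi,(\delta_0\Phi)\psi\ra+\sum_{j,\ell}\Big(\la\pi_{j\ell}\chi,(\delta_{j\ell}\Phi)\psi\ra+\la(\delta_{j\ell}\Phi^*)\chi,\pi_{j\ell}\psi\ra+\la\chi,\sigma_{j\ell}(\delta'_{j\ell}\Phi)\psi\ra\Big).
\end{multline}
A bounded sequence $(\Phi_n)$ of observables is called \emph{slow} if all the above commutators of $\Phi_n$ and $\Phi_n^*$, multiplied on the right by $(H_f+1)^{-1}$, tend to zero in norm. In this case $(H_f+1)\Phi_n(H_f+1)^{-1}$ is uniformly bounded, so products of slow sequences are slow.

\begin{Lemma}\label{lem:slow}
Let $(\psi_n)$ be a $j$-extremal sequence in $\Ran P$ and let $(\Phi_n)$ be slow. Then $(\Phi_n\psi_n)$ is $j$-extremal and
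\[
 \big\la(v_j-c(\lambda)e_3)\psi_n,\Phi_n\psi_n\big\ra\to0\qquad\text{in }\C^3 .
\]
\end{Lemma}

\begin{proof}
Let $\varphi_n=\Phi_n\psi_n$ and $c=c(\lambda)$. By \eqref{commutator} we have $|\la(H-\lambda)\chi,\varphi_n\ra|\le o(1)\|(H+i)\chi\|$, uniformly in $\chi\in D(H)$. Thus $(\varphi_n)$ is a Weyl sequence, and for the same reason so is $(\Phi_n^*\Phi_n\psi_n)$. The sequence $v_{j3}\varphi_n=\Phi_nv_{j3}\psi_n+o(1)$ is bounded, and $(1-P)\varphi_n\to0$. Therefore
\begin{align*}
 \la\varphi_n,(Pv_{j3}P-c)\varphi_n\ra&=\la\varphi_n,(v_{j3}-c)\varphi_n\ra+o(1)\\
 &=\la\Phi_n^*\Phi_n\psi_n,(Pv_{j3}P-c)\psi_n\ra+o(1).
\end{align*}
This tends to zero by Lemma \ref{lem:extremal}(i), so $(\varphi_n)$ is $j$-extremal. The last assertion now follows from both parts of Lemma \ref{lem:extremal}.
\end{proof}

\section{The velocity bound}
\label{sec:velocity}

\begin{Theorem}\label{thm:main}
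Let $H$ be the Hamiltonian \eqref{H}, with arbitrary $N\ge1$ and $\alpha,\Lambda>0$. Then
\[
 c(\lambda)\le1\qquad\text{for all }\lambda\in\R .
\]
\end{Theorem}

\noindent\emph{Remark:} Equivalently, $\limsup|\la\psi_n,v_j\psi_n\ra|\le1$ whenever $\|\psi_n\|=1$ and $(H-\lambda)\psi_n\to0$. The theorem thus excludes superluminal dressed electrons without requiring them to be described by eigenvectors in Fock space.

\medskip
From here to the end of the proof we fix $\lambda$ and \emph{assume that $c:=c(\lambda)>1$}. By \eqref{defc} and the compactness of the unit sphere, there are an index $j$, a unit vector $e$, and a normalized Weyl sequence in $\Ran P$ with $\la\psi_n,e\cdot v_j\psi_n\ra\to c$. We number the electrons and choose the coordinate axes so that $j=1$ and $e=e_3$. We then choose the polarization vectors homogeneous of degree zero and smooth away from the $k_3$-axis.

Given a normalized sequence $(\psi_n)$, we say that electron $j$ \emph{escapes} if
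$\|\one(|x_j-x_1|\le L)\psi_n\|\to0$ for every $L$. We say that it is \emph{attached} if
\[
 \lim_{L\to\infty}\limsup_{n\to\infty}\|\one(|x_j-x_1|\ge L)\psi_n\|=0 .
\]

\begin{Lemma}\label{lem:cluster}
There are a normalized sequence $(\psi_n)$ in $\Ran P$ and a set $\CC\subset\{1,\dots,N\}$ with $1\in\CC$, such that the electrons in $\CC$ are attached, all others escape, and $(\psi_n)$ is $j$-extremal for every $j\in\CC$.
\end{Lemma}

\begin{proof}
Among the normalized $1$-extremal sequences in $\Ran P$, choose one with the largest number of escaping electrons. Let $\CC$ be the set of the remaining electrons.

Suppose that $j\in\CC$ is not attached. Let $\Theta:\R^3\to[0,1]$ be smooth, zero near the origin, and equal to $1$ outside the unit ball. Along a subsequence there are $L_n\to\infty$ such that $\Theta_n=\Theta((x_j-x_1)/L_n)$ satisfies $\inf_n\|\Theta_n\psi_n\|>0$. The sequence $(\Theta_n)$ is slow. By Lemma \ref{lem:slow}, $P\Theta_n\psi_n=\Theta_n\psi_n+o(1)$ is $1$-extremal. After normalization, it has $j$ as an escaping electron in addition to the previous ones. This contradicts our choice.

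For $j\in\CC$ apply \eqref{commutator} with $\chi=\psi=\psi_n$ and $\Phi=L\tanh((x_{j3}-x_{13})/L)$. It gives
\[
 \Re\big\la(v_{j3}-v_{13})\psi_n,\ \cosh^{-2}\big((x_{j3}-x_{13})/L\big)\psi_n\big\ra\to0
\]
for each $L$. Since $j$ is attached, letting $L\to\infty$ shows that $\la\psi_n,(v_{j3}-v_{13})\psi_n\ra\to0$.
\end{proof}

We now single out the photons with momenta of order $\kappa$, for a small $\kappa>0$, and rescale them. Since $c>1$, we can fix a function $\eta\in C_0^\infty(\{|k_\perp|>2\})$ with $0\le\eta\le1$ that does not vanish identically on the cone $\{|k|=ck_3\}$. Define an isometry $J:\hh\to\hh\oplus\hh$ by
\[
 (Jh)(k)=\Big(\eta(k)\,\kappa^{3/2}h(\kappa k),\ \sqrt{1-\eta(k/\kappa)^2}\,h(k)\Big).
\]
Then $\Gamma(J):\FF\to\FF\otimes\FF$ is an isometry, and
\begin{equation}\label{intertwine}
 \Gamma(J)\phi(h)=\phi(Jh)\Gamma(J),\qquad
 \Gamma(J)H_f=\big(\kappa\, d\Gamma(\tom)\otimes1+1\otimes H_f\big)\Gamma(J).
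\end{equation}
In the rest of the proof, operators on $\FF$ are understood to act on the \emph{first} factor of $\FF\otimes\FF$. This applies in particular to the number operator $\NN$. By \eqref{intertwine} and $\tom\ge1$,
\begin{equation}\label{Nbound}
 \kappa\,\|\NN\,\Gamma(J)\psi\|\le\|H_f\psi\| .
\end{equation}

Put $\xi_j=\kappa x_j$. For small $\kappa$, the first components of $JG_\ell(x_j)$ and $JF_\ell(x_j)$ are $\kappa g_{j\ell}$ and $\kappa^2f_{j\ell}$. Here $g_{j\ell}=e^{-ik\cdot\xi_j}g_\ell$ and $f_{j\ell}=e^{-ik\cdot\xi_j}f_\ell$, with the $\kappa$-independent $C_0^\infty$-functions
\[
 g_\ell=\sqrt\alpha\,\eta\,|k|^{-1/2}\varepsilon_\ell,\qquad f_\ell=-i\sqrt\alpha\,\eta\,|k|^{-1/2}(k\wedge\varepsilon)_\ell .
\]
Fix $\zeta_0\in C_0^\infty(\{|y|<2\})$ with $0\le\zeta_0\le1$ and $\zeta_0=1$ on the unit ball. For $\rho\ge1$ let
\[
 \zeta=\zeta_0\Big(\frac{y-\xi_1}{\rho}\Big),\qquad \NN_\rho=d\Gamma(\zeta^2),\qquad
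 \NN_\partial=d\Gamma\big(\one(\rho\le|y-\xi_1|<2\rho)\big).
\]
Operators of the form $d\Gamma(w(y))$ are multiplication operators in the photon position representation, so they commute with each other.

After passing to a subsequence of the sequence in Lemma \ref{lem:cluster}, we can choose $\kappa=\kappa_n\to0$ and $\rho=\rho_n\ge\kappa_n^{-2}$ such that $\Psi=\Gamma(J)\psi_n$ satisfies
\begin{align}
 &\rho\,\kappa^{-1}\|(H-\lambda)\psi_n\|\to0,\label{c1}\\
 &\rho\,\|\one(|\xi_j-\xi_1|\le3\rho)\Psi\|\to0\qquad(j\notin\CC),\label{c2}\\
 &\|\NN\Psi\|\le C\kappa^{-1},\qquad\|\NN_\partial\Psi\|\le C\kappa .\label{c3}
\end{align}
Indeed, given a large integer $m$, let $\kappa=1/m$ and consider the radii $\rho=2^lm^2$ with $1\le l\le m^4$. Choose $n$ so large that the left sides of \eqref{c1} and \eqref{c2} are less than $1/m$ for all these radii. The first bound in \eqref{c3} follows from \eqref{Nbound}. The $m^4$ shells are disjoint, so the corresponding numbers $\|\NN_\partial\Psi\|^2$ add up to at most $\|\NN\Psi\|^2\le Cm^2$. Hence one of the radii satisfies the second bound in \eqref{c3}.

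Since $\kappa\to0$ and the electrons in $\CC$ are attached, we also have
\begin{equation}\label{c4}
 \|\one(|\xi_j-\xi_1|\ge\epsilon)\Psi\|\to0\qquad(j\in\CC,\ \epsilon>0).
\end{equation}
From now on the index $n$ is mostly suppressed, and limits and $o(1)$ refer to $n\to\infty$. We write $\la T\ra=\la\Psi,T\Psi\ra$ and $\Xi_{j\ell}=\Gamma(J)v_{j\ell}\psi_n$. The vectors $\Xi_{j\ell}$ are bounded uniformly in $n$.

For a $\xi$-dependent bounded operator $\Phi$ on $\FF$, let $\hat\Phi=\Gamma(J)^*\Phi\,\Gamma(J)$ and
\[
 \DD_0\Phi=i[d\Gamma(\tom),\Phi],\qquad
 \DD_{j\ell}\Phi=\partial_{j\ell}\Phi+i[\phi(g_{j\ell}),\Phi],\qquad
 \DD'_{j\ell}\Phi=i[\phi(f_{j\ell}),\Phi],
\]
where $\partial_{j\ell}=\partial/\partial\xi_{j\ell}$. The symbol $\DD$ stands for any of these derivations. By \eqref{intertwine},
\begin{equation}\label{deltas}
 \delta_0\hat\Phi=\kappa\,\widehat{\DD_0\Phi},\qquad
 \delta_{j\ell}\hat\Phi=\kappa\,\widehat{\DD_{j\ell}\Phi},\qquad
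 \delta'_{j\ell}\hat\Phi=\kappa^2\,\widehat{\DD'_{j\ell}\Phi}.
\end{equation}
All operators $\Phi$ used below are built from resolvents $(1+d\Gamma(w))^{-1}$ with smooth weights $w$, and from Weyl and field operators with Schwartz test functions. Their derivatives, which we compute explicitly, are $\NN$-bounded uniformly in $\xi$. So they preserve $D(d\Gamma(\tom))$, and $\hat\Phi$ is an observable. Dividing \eqref{commutator} by $\kappa$ and using \eqref{c1}, we obtain the \emph{virial identity}
\begin{equation}\label{virial}
 \la\DD_0\Phi\ra+\frac12\sum_{j,\ell}\Big(\la\Xi_{j\ell},(\DD_{j\ell}\Phi)\Psi\ra+\la(\DD_{j\ell}\Phi^*)\Psi,\Xi_{j\ell}\ra\Big)
 +\kappa\sum_{j,\ell}\la\sigma_{j\ell}\DD'_{j\ell}\Phi\ra\to0 ,
\end{equation}
valid whenever $\|\Phi\|\le C\rho$.

We call a sequence of operators $T$ \emph{negligible} if $\|T\chi\|\le C\rho^{-1}\|(\NN+1)\chi\|$, uniformly in $n$ and $\xi$. By \eqref{c3} this implies $T\Psi\to0$. We call $\Phi$ \emph{tame} if $\Phi$ and $\Phi^*$ are uniformly bounded on $\FF$ and on $D(\NN)$, and if each of the operators $\DD\Phi$ and $\DD\Phi^*$ is the sum of a uniformly bounded and a negligible one. Sums, products and adjoints of tame sequences are tame. If $\Phi$ is tame, then $\hat\Phi$ is slow by \eqref{deltas} and \eqref{Nbound}. Lemmas \ref{lem:slow} and \ref{lem:cluster} therefore give the \emph{replacement rule}
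\begin{equation}\label{replace}
 \la\Xi_j,\Phi\Psi\ra=c\,e_3\,\la\Phi\ra+o(1)\qquad(j\in\CC,\ \Phi\text{ tame}).
\end{equation}

The energy bound \eqref{c3} allows $\NN_\rho$ to be as large as $\kappa^{-1}$. The next lemma shows that, in probability, it is of order one.

\begin{Lemma}\label{lem:front}
Let $\epsilon_M=\limsup_{n\to\infty}\|\one(\NN_\rho>M)\Psi\|$. Then $\epsilon_M\to0$ as $M\to\infty$.
\end{Lemma}

\begin{proof}
Fix a sign $\pm$. The upper sign concerns the photons ahead of the cluster, the lower sign those behind it. Let
\[
 X=\log\sum_{j\in\CC}e^{\pm\xi_{j3}} .
\]
Then $X\ge\pm\xi_{j3}$ for $j\in\CC$. The only non-vanishing first derivatives of $X$ are $\partial_{j3}X=\pm p_j$, $j\in\CC$. The functions $p_j\ge0$ have bounded derivatives and satisfy $\sum_{j\in\CC}p_j=1$. For $u\ge1$ put
\[
 \theta_u=\theta(\pm y_3-X-u),\qquad Z_u=d\Gamma(\zeta^2\theta_u),\qquad R_u=(1+Z_u)^{-1},\qquad Q_u=1-R_u .
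\]
We fix $L\ge1$ and apply \eqref{virial} to the self-adjoint operator
\[
 \Phi=\int_L^{3\rho}Q_u\,du .
\]
Roughly speaking, $Q_u$ indicates the presence of a photon at distance greater than $u$ from the cluster, so $\Phi$ measures the distance of the outermost photon.

We have $\DD Q_u=R_u(\DD Z_u)R_u$. With $\theta_u'=\theta'(\pm y_3-X-u)\le2\theta_u$,
\[
 0\le-\partial_uQ_u=R_u\,d\Gamma(\zeta^2\theta'_u)\,R_u\le1 .
\]
Writing $\zeta^2\theta_u=\zeta\theta_u\zeta$ and using Lemmas \ref{lem:comm} and \ref{lem:fock}, we find
\begin{align}
 \DD_0Q_u&=T_u+2\Re\,R_u\,d\Gamma\big(\zeta\theta_u\,i[\tom,\zeta]\big)R_u,
 \qquad \partial_uQ_u\le T_u\le-\partial_uQ_u,\label{d1}\\
 \partial_{j\ell}Q_u&=(\partial_{j\ell}X)\,\partial_uQ_u+T'_u,\qquad |T'_u|\le C\rho^{-1}\NN_\partial,\label{d2}\\
 \|[\phi(h),Q_u]\|&\le\|\zeta\theta_u^{1/2}h\|\qquad(h\in\hh).\label{d3}
\end{align}
Here $T_u=R_u\,d\Gamma(\zeta\, i[\tom,\theta_u]\zeta)R_u$, and $T_u'$ is the multiplication operator that comes from the $\xi_1$-dependence of $\zeta$. Since $\|[\tom,\zeta]\|\le C/\rho$ by Lemma \ref{lem:zeta}, these formulas show that $Q_L$ and $p_jQ_L$ are tame.

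On the support of $\zeta$ we have $\pm y_3-X-3\rho\le-\rho$. Hence $Q_{3\rho}\le e^{-2\rho}\NN$ is negligible, and
\begin{equation}\label{telescope}
 -\int_L^{3\rho}\partial_uQ_u\,du\;\Psi=Q_L\Psi+o(1).
\end{equation}
We now estimate the contributions to \eqref{virial}.

\emph{Motion of the photons.} By Lemmas \ref{lem:fock}(i) and \ref{lem:zeta}, the expectation of the second term in \eqref{d1} is bounded in absolute value by
\[
 C\|\NN^{1/2}\Psi\|\big(\rho^{-1}\|\NN_\partial^{1/2}\Psi\|+\rho^{-2}\|\NN^{1/2}\Psi\|\big)
 \le C\big(\rho^{-1}\kappa^{1/2}+\rho^{-2}\kappa^{-1}\big)=o(\rho^{-1}).
\]
We used \eqref{c3}, the inequality $\NN_\partial^{1/2}\le\NN_\partial$, and the fact that $R_u$ commutes with $\NN$ and $\NN_\partial$. Integrating over $u$ and using \eqref{telescope}, we get
\begin{equation}\label{t1}
 |\la\DD_0\Phi\ra|\le\la Q_L\ra+o(1).
\end{equation}

\emph{Motion of the electrons.} By \eqref{d2}, \eqref{c3} and \eqref{telescope}, we have $(\partial_{j\ell}\Phi)\Psi=-(\partial_{j\ell}X)Q_L\Psi+o(1)$. The replacement rule \eqref{replace} gives
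\begin{equation}\label{t2}
 \sum_{j,\ell}\Re\la\Xi_{j\ell},(\partial_{j\ell}\Phi)\Psi\ra
 =\mp\sum_{j\in\CC}\Re\la\Xi_{j3},p_jQ_L\Psi\ra+o(1)=\mp c\,\la Q_L\ra+o(1).
\end{equation}

\emph{Emission and absorption.} In the $y$-representation, $g_{j\ell}$ is a fixed Schwartz function translated by $\xi_j$. If $j\in\CC$, then $X\ge\pm\xi_{j3}$ and hence
\[
 \|\theta_u^{1/2}g_{j\ell}\|\le\|\theta(\pm y_3-u)^{1/2}g_\ell\|\le Cu^{-2}.
\]
By \eqref{d3} it follows that $\|[\phi(g_{j\ell}),\Phi]\|\le C/L$. If $j\notin\CC$, we use instead that
$\|\zeta g_{j\ell}\|\le C\,\one(|\xi_j-\xi_1|\le3\rho)+C\rho^{-2}$.
Then \eqref{d3} and \eqref{c2} give $[\phi(g_{j\ell}),\Phi]\Psi\to0$. The same bounds hold with $f_{j\ell}$ in place of $g_{j\ell}$.

Inserting these bounds, \eqref{t1} and \eqref{t2} into \eqref{virial}, we conclude that
\begin{equation}\label{frontbound}
 (c-1)\limsup_{n\to\infty}\la Q_L\ra\le C/L
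\end{equation}
for both signs, with $C$ independent of $L$.

We now display the sign in the notation. On the set where $|\xi_j-\xi_1|\le1$ for all $j\in\CC$, we have $X^\pm\le\pm\xi_{13}+1+\log N$. There, for every $y$,
\[
 \theta_L^++\theta_L^-\ge\vartheta:=\theta(-L-1-\log N),
\]
so that $\vartheta\NN_\rho\le Z_L^++Z_L^-$. By \eqref{c4} this set has probability tending to one. Since $\one(Z_L^\pm>1)\le2Q_L^\pm$, inequality \eqref{frontbound} shows that $\epsilon_M^2\le C/L$ for $M\ge2/\vartheta$. As $L$ was arbitrary, the lemma follows.
\end{proof}

Next we show that the soft field evolves as if it were driven by a classical current. Let $\Omega=\tom-ck_3$ be the photon energy in the frame of the cluster. Since $\partial_{k_3}\Omega\le1-c<0$, integration by parts shows that $s\mapsto\la h',e^{-is\Omega}h\ra$ decays rapidly for all $h,h'\in C_0^\infty$. Given $h\in C_0^\infty(\R^3\times\{1,2\})$, define
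\[
 h_s=e^{-ik\cdot\xi_1}e^{-is\Omega}h,\qquad W_s=e^{i\phi(h_s)},\qquad
 \gamma(s)=2c\,|\CC|\,\Im\la g_3,e^{-is\Omega}h\ra .
\]

\begin{Lemma}\label{lem:phase}
For every $s>0$,
\[
 \exp\Big(i\int_{-s}^s\gamma(r)\,dr\Big)\la W_s\ra-\la W_{-s}\ra\to0 .
\]
\end{Lemma}

\begin{proof}
Fix $M\ge1$ and let $K=(1+\NN_\rho/M)^{-1}$. We will apply \eqref{virial} to $\Phi=KW_sK$.

We first check that the operators involved are tame. By Lemmas \ref{lem:zeta} and \ref{lem:fock}, $\DD_0\NN_\rho$ and $\partial_{j\ell}\NN_\rho$ are negligible, and $\|[\phi(g),K]\|\le M^{-1/2}\|g\|$ for $g\in\hh$. Thus $K$ is tame, and
\begin{equation}\label{DK}
 \DD K=(\text{an operator of norm at most }CM^{-1/2})+(\text{a negligible operator}),
\end{equation}
with $C$ independent of $M$. Now let $b=e^{-ik\cdot\xi_1}b_0$ with a fixed $b_0\in C_0^\infty$. In the decomposition
\begin{equation}\label{split}
 \phi(b)=\phi(\zeta b)+\phi((1-\zeta)b)
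\end{equation}
the second term is negligible, because $\|(1-\zeta)b\|\le C/\rho$. The first term becomes uniformly bounded when multiplied by $K$ on either side, by Lemma \ref{lem:fock}(ii). According to Lemma \ref{lem:weyl}, each $\DD W_s$ is the product of $W_s$, in either order, with an operator of the form $i\phi(b)+(\text{bounded function of }\xi)$. Hence $W_sK$ is tame. The operator $K\phi(\zeta b)$ is tame as well. Indeed,
\[
 \DD\big(K\phi(\zeta b)\big)=-M^{-1}\big[K\,\DD\NN_\rho\big]\big[K\phi(\zeta b)\big]+K\,\DD\phi(\zeta b).
\]
Up to negligible operators and bounded functions of $\xi$, both $\DD\NN_\rho$ and $\DD\phi(\zeta b)$ have the form $\phi(\zeta b')$ with $\|b'\|\le C$. The adjoints are treated in the same way.

We now evaluate \eqref{virial}. Put $E(s)=\la KW_sK\ra$. By \eqref{DK}, the terms in which a derivation acts on $K$ contribute at most $CM^{-1/2}+o(1)$, with $C$ independent of $M$ and $s$. The spin terms tend to zero because of the factor $\kappa$. Among the derivatives $\partial_{j\ell}W_s$ only those with $j=1$ are non-zero, and by Lemma \ref{lem:weyl}
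\[
 K(\partial_{1\ell}W_s)K=iK\big(\phi(b)+\Im\la b,h_s\ra\big)W_sK,\qquad b=-ik_\ell h_s .
\]
By \eqref{split}, this operator and its adjoint are tame up to negligible terms. So \eqref{replace} applies, and these derivatives contribute $c\la K(\partial_{13}W_s)K\ra+o(1)$. Finally,
\[
 i[\phi(g_{j\ell}),W_s]=-2i\,\Im\big\la g_\ell,e^{ik\cdot(\xi_j-\xi_1)}e^{-is\Omega}h\big\ra\,W_s .
\]
The coefficient is a continuous function of $\xi_j-\xi_1$ that vanishes at infinity. By \eqref{c2} it may be replaced by $0$ if $j\notin\CC$, and by \eqref{c4} it may be replaced by its value at the origin if $j\in\CC$. By \eqref{replace}, these terms contribute $-i\gamma(s)E(s)+o(1)$.

The definition of $h_s$ implies $\DD_0W_s+c\,\partial_{13}W_s=-\partial_sW_s$. Therefore \eqref{virial} becomes
\[
 \limsup_{n\to\infty}|E'(s)+i\gamma(s)E(s)|\le CM^{-1/2}.
\]
For fixed $M$, \eqref{split} shows that $E'(s)$ is bounded uniformly in $n$ on compact $s$-intervals. We may thus integrate, and Fatou's lemma gives
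\[
 \limsup_{n\to\infty}\Big|\exp\Big(i\int_{-s}^s\gamma\Big)E(s)-E(-s)\Big|\le 2Cs\,M^{-1/2}.
\]
It remains to let $M\to\infty$. We have $|E(\pm s)-\la W_{\pm s}\ra|\le2\|(1-K)\Psi\|$ and
$\limsup_n\|(1-K)\Psi\|\le M^{-1/2}+\epsilon_{\sqrt M}$. This tends to zero by Lemma \ref{lem:front}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $\sum_\nu\varepsilon_3(k,\nu)^2=1-k_3^2/|k|^2$, which equals $1-c^{-2}$ on the Cherenkov cone. Hence
\begin{equation}\label{FT}
 \int_{\R}\la g_3,e^{-is\Omega}g_3\ra\,ds=2\pi\alpha\Big(1-\frac1{c^2}\Big)\int\frac{\eta(k)^2}{|k|}\,\delta(|k|-ck_3)\,dk>0 .
\end{equation}
This is, up to a constant, the Frank-Tamm emission rate \cite{FT}. By \eqref{FT} and $|\CC|\ge1$, we can choose $h$ to be a real multiple of $ig_3$ such that
\begin{equation}\label{pi}
 \int_\R\gamma(s)\,ds=\pi .
\end{equation}

On the other hand, we claim that $\la W_s\ra$ is close to its vacuum value $w_0=e^{-\|h\|^2/2}$ for most $s$. The kernel $\la h_s,h_{s'}\ra$ is an integrable function of $s-s'$, so $\int_\R|h_s\ra\la h_s|\,ds\le C$ as an operator on $\hh$. Let $\chi=\one(\NN_\rho\le M)\Psi$. Then
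\[
 \int_\R\|a(\zeta h_s)\chi\|^2\,ds\le C\la\chi,\NN_\rho\chi\ra\le CM .
\]
Moreover, $a((1-\zeta)h_s)\chi\to0$ locally uniformly in $s$, by \eqref{c3}. Lemma \ref{lem:weyl}(iii) gives
\[
 |\la W_s\ra-w_0|\le4\|\Psi-\chi\|+4\|h\|^{-1}\|a(h_s)\chi\| .
\]
By the Cauchy-Schwarz inequality it follows that, for all $\tau>0$,
\[
 \limsup_{n\to\infty}\frac1\tau\int_\tau^{2\tau}|\la W_{\pm s}\ra-w_0|\,ds\le4\epsilon_M+C\sqrt{M/\tau}.
\]
Combining this with Lemma \ref{lem:phase} and dominated convergence, we obtain
\[
 \frac{w_0}\tau\int_\tau^{2\tau}\Big|\exp\Big(i\int_{-s}^s\gamma\Big)-1\Big|\,ds\le8\epsilon_M+C\sqrt{M/\tau}.
\]
By \eqref{pi}, the limit $\tau\to\infty$ gives $2w_0\le8\epsilon_M$ for every $M$. This contradicts Lemma \ref{lem:front}. Hence the assumption $c(\lambda)>1$ was false.
\end{proof}

The bound of Theorem \ref{thm:main} is optimal.

\begin{Proposition}\label{prop:sharp}
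If $V_1=0$, then $\sup_\lambda c(\lambda)=1$.
\end{Proposition}

\begin{proof}
The momentum $\Pi=\sum_j(\pi_{j3}-A_{j3})+d\Gamma(k_3)$ generates the translations along $e_3$, so it commutes with $H$. The operators $A_{j\ell}$ and $B_{j\ell}$ are infinitesimally form bounded with respect to $H_f$. By the diamagnetic inequality $|\nabla|\psi||\le|\pi\psi|$ \cite[Theorem 2.1]{GK}, $V$ is infinitesimally form bounded with respect to $\sum_j\pi_j^2$. Since $\pm d\Gamma(k_3)\le H_f$, it follows that $\pm u'\Pi\le H+C_{u'}$ for every $u'\in(0,1)$.

Let $0<u<1$. By the preceding bound with $u'>u$, the function $(E,p)\mapsto E-up$ attains its minimum on the joint spectrum of $(H,\Pi)$, say at $(\lambda,p)$. Choose normalized vectors $\psi_n$ whose joint spectral supports shrink to this point. Using $e^{iqx_{13}}\psi_n$ as a trial state for $H-u\Pi$, we see from \eqref{boost} that
\[
 \liminf_{n\to\infty}\ q\big(\la\psi_n,v_{13}\psi_n\ra-u\big)+q^2\ge0\qquad\text{for all }q\in\R .
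\]
Hence $\la\psi_n,v_{13}\psi_n\ra\to u$, and so $c(\lambda)\ge u$.
\end{proof}

\section{Pointwise bounds outside the light cone}
\label{sec:cone}

We now turn Theorem \ref{thm:main} into statements about the time evolution. The mean velocity of the $j$th electron during the time $t$ is
\[
 \bar v_j(t)=\frac1t\int_0^te^{isH}v_je^{-isH}\,ds ,
\]
which gives a meaning to $(x_j(t)-x_j(0))/t$ on all of $D(H)$. The first result is uniform in the initial state, including the state of the photons.

\begin{Theorem}\label{thm:mean}
For every $E\in\R$ and $j=1,\dots,N$,
\[
 \limsup_{|t|\to\infty}\ \sup_{|e|=1}\big\|e\cdot\bar v_j(t)\,\one(H\le E)\big\|\le1 .
\]
\end{Theorem}

\begin{proof}
Let $c>1$. By Theorem \ref{thm:main} and compactness, the set $\sigma(H)\cap(-\infty,E]$ is covered by finitely many bounded open intervals $I_l$ such that $\|\one_{I_l}(H)\,e\cdot v_j\one_{I_l}(H)\|\le c$ for all unit vectors $e$. Choose real functions $\chi_l\in C_0^\infty(I_l)$ with $\sum_l\chi_l^2\le1$, and with equality on that set.

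Let $Y_t=e\cdot\bar v_j(t)\one(H\le E)$. Conjugation with $e^{isH}$ shifts the interval of integration, so $\|[e^{isH},Y_t]\|\le C|s|/|t|$. By Fourier transformation, $\|[\chi_l(H),Y_t]\|\le C/|t|$. Therefore
\[
 Y_t=\sum_lY_t\,\chi_l(H)^2=\Big(\sum_l\chi_l(H)\,e\cdot\bar v_j(t)\,\chi_l(H)\Big)\one(H\le E)+O(1/|t|).
\]
The operator in parentheses lies between $-c$ and $c$.
\end{proof}

\begin{Theorem}\label{thm:halfspace}
Let $f\in C_0^\infty(\R)$, $c>1$ and $m\in\mathbb N$. There is a constant $C$ such that
\[
 \big\|\one(e\cdot x_j\ge a+d)\;e^{-itH}f(H)\;\one(e\cdot x_j\le a)\big\|\le C\,(1+d)^{-m}
\]
for all $j$, all unit vectors $e$, all $a,t\in\R$, and all $d\ge c|t|$.
\end{Theorem}

\begin{proof}
We treat $t\ge0$; the case $t\le0$ is the same. We may assume that $d$ is large. Let $X=e\cdot x_j$, and write $U(q)=e^{iqX}Ue^{-iqX}$ for a bounded operator $U$.

If $U=F(H)$ with $F\in C_0^\infty(\R)$, then $U(q)=F(H-q\,e\cdot v_j+q^2)$ by \eqref{boost}. Since $v_j$ is $H$-bounded, the Helffer-Sj\"ostrand formula shows that $q\mapsto U(q)$ is smooth in norm. Its derivatives are bounded uniformly in $q$ and $e$, and uniformly for $F$ in a bounded subset of $C_0^\infty(\R)$.

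Fix $1<c_1<c_2<c$ and $F\in C_0^\infty(\R;[0,1])$ with $Ff=f$. Let $U=e^{-i\tau H}F(H)$. By Duhamel's formula,
\[
 U'(0)=i\tau e^{-i\tau H}\,e\cdot\bar v_j(\tau)F(H)+e^{-i\tau H}\,i[X,F(H)] .
\]
By Theorem \ref{thm:mean} we can fix $\tau\ge1$ so large that $\|U'(0)\|\le c_1\tau$. Write $t=l\tau+r$ with an integer $l\ge0$ and $0\le r<\tau$. Then
\[
 e^{-itH}f(H)=U^l\tilde U,\qquad \tilde U=e^{-irH}f(H).
\]

Let $\varrho$ be a Schwartz function with $\int\varrho=1$ whose Fourier transform has compact support and is constant near $0$. All higher moments of $\varrho$ vanish. Moreover, $\varrho$ is entire and decays rapidly in horizontal strips. For $0<\beta\le1$ put $U_\beta=\int\varrho(s)U(\beta s)\,ds$. By Taylor's formula,
\[
 \|U_\beta-U\|\le C_p\,\beta^p\qquad\text{for all }p\in\mathbb N .
\]
The function $q\mapsto U_\beta(q)=\int\varrho(s-q/\beta)U(\beta s)\,ds$ is entire. Since $\int\varrho(s+i)\,ds=1$ and $\int s\varrho(s+i)\,ds=-i$,
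\[
 e^{\beta X}U_\beta e^{-\beta X}=\int\varrho(s+i)\,U(\beta s)\,ds=U-i\beta U'(0)+O(\beta^2).
\]
For small $\beta$, the norm of this operator is at most $1+\beta c_1\tau+C\beta^2\le e^{\beta c_2\tau}$. Define $\tilde U_\beta$ in the same way. Then $\|\tilde U_\beta-\tilde U\|\le C_p\beta^p$ and $\|e^{\beta X}\tilde U_\beta e^{-\beta X}\|\le C$.

Replacing $U^l\tilde U$ by $U_\beta^l\tilde U_\beta$, we see that the norm in the theorem is bounded by
\[
 Ce^{-\beta(d-c_2t)}+C_p\,(l+1)\,\beta^p\,(1+C_p\beta^p)^l .
\]
Here $l\le d$ and $d-c_2t\ge(1-c_2/c)d$. The choice $\beta=d^{-1/2}$ and $p=2m+2$ completes the proof.
\end{proof}

For the pointwise bound we use two known facts. By \cite[Theorem 5.1]{GK}, there is a Schr\"odinger operator $S=-\Delta+V-\mathrm{const}$ such that $|e^{-H}\psi|\le e^{-S}|\psi|$ almost everywhere, for all $\psi\in\HH$. Since $V$ belongs to the Kato class, the kernel of $e^{-S}$ is bounded by $Ce^{-|x-x'|^2/8}$ \cite[Sections B6 and B7]{Si}. Thus
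\begin{equation}\label{domination}
 |(e^{-H}\psi)(x)|\le C\int e^{-|x-x'|^2/8}\,|\psi(x')|\,dx'\qquad\text{for a.e. }x\in\R^{3N}.
\end{equation}

\begin{Theorem}\label{thm:pointwise}
Let $H$ be the Hamiltonian \eqref{H}, with arbitrary $N\ge1$ and $\alpha,\Lambda>0$, and let $c>1$.
\begin{enumerate}
\item[(i)] For every $\psi\in\HH$,
\[
 \lim_{|t|\to\infty}\big\|\one(|x|_\infty\ge c|t|)\,e^{-itH}\psi\big\|=0 .
\]
\item[(ii)] For every $f\in C_0^\infty(\R)$ and $m\in\mathbb N$ there is a constant $C$ such that, for all $t\in\R$ and $\varphi\in D(\la x\ra^m)$,
\[
 \big|\big(e^{-itH}f(H)\varphi\big)(x)\big|\le C\,\la x\ra^{-m}\,\|\la x\ra^m\varphi\|
 \qquad\text{for a.e. $x$ with }|x|_\infty\ge c|t| .
\]
\end{enumerate}
\end{Theorem}

\begin{proof}
We first show that, for every $c>1$, $f\in C_0^\infty(\R)$ and $m\in\mathbb N$,
\begin{equation}\label{L2}
 \big\|\one(|x|_\infty\ge r)\,e^{-itH}f(H)\varphi\big\|\le C(1+r)^{-m}\|\la x\ra^m\varphi\|\qquad(r\ge c|t|).
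\end{equation}
Choose $\epsilon>0$ with $(1-2\epsilon)c>1$. Choose finitely many unit vectors such that every $z\in\R^3$ satisfies $e\cdot z\ge(1-\epsilon)|z|$ for one of them. Then $\{|x|_\infty\ge r\}$ is covered by the finitely many half-spaces $\{e\cdot x_j\ge(1-\epsilon)r\}$. To the part $\one(|x|_\infty\le\epsilon r)\varphi$ of $\varphi$ we apply Theorem \ref{thm:halfspace}, with $a=\epsilon r$ and $d=(1-2\epsilon)r$. The remaining part of $\varphi$ has norm at most $C(1+r)^{-m}\|\la x\ra^m\varphi\|$. This proves \eqref{L2}.

The vectors $f(H)\varphi$ with $f\in C_0^\infty(\R)$ and $\varphi\in D(\la x\ra)$ are dense in $\HH$. So (i) follows from \eqref{L2}.

For (ii), let $\tilde f(s)=e^sf(s)$ and $\tilde\psi=e^{-itH}\tilde f(H)\varphi$, so that $e^{-itH}f(H)\varphi=e^{-H}\tilde\psi$. Let $r=|x|_\infty\ge c|t|$. We split the integral in \eqref{domination} at $|x-x'|=\epsilon r$ and use the Cauchy-Schwarz inequality. This gives
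\[
 |(e^{-H}\tilde\psi)(x)|\le C\big\|\one(|\cdot|_\infty\ge(1-\epsilon)r)\,\tilde\psi\big\|+Ce^{-\epsilon^2r^2/16}\|\tilde\psi\| .
\]
The assertion now follows from \eqref{L2}, applied with $\tilde f$ and with the speed $(1-\epsilon)c>1$.
\end{proof}

\appendix
\section{Appendix}

We collect the elementary estimates used in Section \ref{sec:velocity}. Those on Fock space remain valid after taking the tensor product with another Hilbert space, and they are applied there for each fixed $\xi$.

\begin{Lemma}\label{lem:fock}
Let $b,b_1,b_2$ and $w\ge0$ be bounded operators on $\hh$, let $h\in\hh$ and let $\chi\in D(\NN)$.
\begin{enumerate}
\item[(i)] $\|d\Gamma(b)\chi\|\le\|b\|\,\|\NN\chi\|$ and
$|\la\chi,d\Gamma(b_1^*b_2)\chi\ra|^2\le\la\chi,d\Gamma(b_1^*b_1)\chi\ra\la\chi,d\Gamma(b_2^*b_2)\chi\ra$.
\item[(ii)] $\|a(w^{1/2}h)\chi\|\le\|h\|\,\|d\Gamma(w)^{1/2}\chi\|$ and $\|a^*(h)\chi\|^2=\|a(h)\chi\|^2+\|h\|^2\|\chi\|^2$.
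\item[(iii)] $\big\|[\phi(h),(1+d\Gamma(w))^{-1}]\big\|\le\|w^{1/2}h\|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (i) follows from the triangle and Cauchy-Schwarz inequalities in each $n$-photon sector. Part (ii) follows from $w^{1/2}|h\ra\la h|w^{1/2}\le\|h\|^2w$ and the canonical commutation relations. For (iii) let $R=(1+d\Gamma(w))^{-1}$. The commutator equals $R\,(a^*(wh)-a(wh))R$. By (ii), $\|a(wh)R\|\le\frac12\|w^{1/2}h\|$, and $Ra^*(wh)$ obeys the same bound by taking adjoints.
\end{proof}

\begin{Lemma}\label{lem:weyl}
The Weyl operator $W(h)=e^{i\phi(h)}$ is bounded on $D(\NN)$, with a bound depending only on $\|h\|$. Moreover:
\begin{enumerate}
\item[(i)] $i[\phi(g),W(h)]=-2i\Im\la g,h\ra\,W(h)$.
\item[(ii)] If $h$ depends differentiably on a parameter, with derivative $\dot h$, then on $D(\NN)$
\[
 \dot W=i\big(\phi(\dot h)+\Im\la\dot h,h\ra\big)W=iW\big(\phi(\dot h)-\Im\la\dot h,h\ra\big).
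\]
For $h\in D(\tom)$, the commutator $i[d\Gamma(\tom),W(h)]$ is given by this formula with $\dot h=i\tom h$.
\item[(iii)] For $h\ne0$,
$\ \big|\la\chi,(W(h)-e^{-\|h\|^2/2})\chi\ra\big|\le4\|h\|^{-1}\|\chi\|\,\|a(h)\chi\|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The first statement and parts (i) and (ii) are standard consequences of $[\phi(g),\phi(h)]=2i\Im\la g,h\ra$ and of the identity $\Gamma(U)W(h)\Gamma(U)^*=W(Uh)$ for unitary $U$. For (iii), let $\Pi_0$ be the projection onto the kernel of $a(h)$ and let $T=W(h)-e^{-\|h\|^2/2}$. Then $\Pi_0T\Pi_0=0$, $\|T\|\le2$, and $\|(1-\Pi_0)\chi\|\le\|h\|^{-1}\|a(h)\chi\|$.
\end{proof}

\begin{Lemma}\label{lem:zeta}
Let $\zeta=\zeta_0((y-\xi_1)/\rho)$ be as in Section \ref{sec:velocity}. Then, for all $h\in\hh$,
\[
 \|[\tom,\zeta]h\|\le C\rho^{-1}\big\|\one(\rho\le|y-\xi_1|<2\rho)\,h\big\|+C\rho^{-2}\|h\| .
\]
\end{Lemma}

\begin{proof}
Write $\zeta=\int\hat\zeta_0(p)\,e^{ip\cdot(y-\xi_1)/\rho}\,dp$. Then
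\[
 [\tom,\zeta]=\int\hat\zeta_0(p)\big(\tom(k)-\tom(k-p/\rho)\big)e^{ip\cdot(y-\xi_1)/\rho}\,dp .
\]
Since $\tom$ has bounded second derivatives, Taylor's formula gives $i[\tom,\zeta]=\nabla\tom\cdot\nabla\zeta+O(\rho^{-2})$ in norm. It remains to note that $\nabla\tom$ is bounded and that $\nabla\zeta=O(\rho^{-1})$ is supported in the shell.
\end{proof}

\end{document}
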